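\documentclass[reqno,a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\e{\varepsilon}
\def\Om{\Omega}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\Mid}{Mid}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Rm}{Rm}

\title{Quantitative stability for midpoint sets\\ in Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a set of positive volume in a Riemannian $n$-manifold, and let $\delta(A)$ be
the volume gained by adding to $A$ the geodesic midpoints of all pairs of its points.
Inside any ball below the classical bound for the convexity radius, we prove that $A$ differs
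from its geodesic convex hull by a set of volume $O(\delta(A)^{1/(n+1)})$.
The exponent is asymptotically optimal: in general it cannot exceed $1/(n-1)$.
We also determine when the linear estimate known in $\R^n$ survives.
It holds on surfaces and in constant curvature, and in every other case all exponents larger than $1/2$ fail.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a smooth complete Riemannian manifold of dimension $n\ge2$, with distance $d$ and
(outer) volume $|\cdot|$. We call a closed ball $\Om\subset M$ of radius $R$ \emph{regular} if, for some $\kappa>0$,
$$
\sec\le\kappa\ \text{ on }\Om,\qquad R<\frac{\pi}{2\sqrt\kappa},\qquad
\operatorname{inj}(x)>2R\quad\forall\,x\in\Om.
$$
Small balls in any manifold are regular. So are all balls in a Cartan--Hadamard manifold,
and all spherical caps smaller than a hemisphere.
Two points $x,y$ of a regular ball are joined by a unique minimizing geodesic
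$[0,1]\ni t\mapsto\gamma(x,y;t)$, and it stays in the ball \cite[Theorem 6.4.8]{petersen}.
For $A\subset\Om$, let $\co(A)$ be the smallest geodesically convex set containing $A$, and define the
\emph{midpoint set} and the \emph{deficit} of $A$ by
$$
\Mid(A):=\bigl\{\gamma(x,y;\tfrac12):x,y\in A\bigr\},\qquad \delta(A):=|\Mid(A)|-|A|\ge0.
$$
Convex sets have zero deficit. We want to know to what extent $\delta(A)$ controls $|\co(A)\setminus A|$.

In $\R^n$ we have $\Mid(A)=\frac12(A+A)$, and this is the stability problem for the Brunn--Minkowski
inequality with equal summands. On the line it is solved by the following consequence of Freiman's
theorem \cite{freiman}; see \cite[Theorem 1.1]{fj} for a proof.

\begin{theorem}\label{thm:freiman}
For every compact set $E\subset\R$,
$$
\bigl|\tfrac12(E+E)\setminus E\bigr|\ge\tfrac12\min\bigl\{|\co(E)\setminus E|,|E|\bigr\}.
$$
\end{theorem}

In higher dimension, Christ \cite{christ} proved a qualitative statement, and Figalli and Jerison \cite{fj}
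obtained a bound by a small power of the deficit. The optimal bound is linear. It was proved in \cite{fjsharp} for $n\le3$,
and by van Hintum, Spink and Tiba \cite{hst} for all $n$. For the sharp Euclidean theory with two different sets, see \cite{fht}.

On manifolds, the Brunn--Minkowski inequality is due to Cordero-Erausquin, McCann and Schmuckenschl\"ager \cite{cms}.
Balogh and Krist\'aly \cite{bk} pointed out that neither equality nor stability results were available on curved spaces,
and that the Euclidean arguments do not apply there. They settled the equality cases and estimated the deficit in terms of the
optimal transport map (see also \cite{farooqui}). In particular, under positive Ricci curvature and away from the cut locus,
equality forces the two sets to coincide with a single convex set, up to null sets.
To our knowledge, no rate of convergence to a convex set was known in the curved setting, even for equal sets on the round sphere.
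Our main theorem gives such a rate for equal sets, with no assumption on the sign of the curvature.

\begin{theorem}\label{thm:main}
Let $\Om$ be a regular ball and $v>0$. There is $C=C(\Om,v)$ such that every measurable set $A\subset\Om$ with $|A|\ge v$ satisfies
$$
|\co(A)\setminus A|\le C\,\delta(A)^{\frac1{n+1}}.
$$
\end{theorem}

In contrast with the Euclidean case, the exponent really does deteriorate with the dimension, and at this rate.

\begin{theorem}\label{thm:example}
For every $n\ge3$ there are a complete metric on $\R^n$, a regular ball $\Om$, and compact sets $A_j\subset\Om$ such that
$\inf_j|A_j|>0$, $0<\delta(A_j)\to0$, and, for some $c>0$,
$$
|\co(A_j)\setminus A_j|\ge c\,\delta(A_j)^{\frac1{n-1}}.
$$
\end{theorem}

Thus the best exponent valid on all $n$-manifolds is $1/n+O(1/n^2)$. For $n\ge3$ we do not determine its exact value.
Our last result identifies all the geometries in which the estimate is linear.

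\begin{theorem}\label{thm:dichotomy}
Let $\Om$ be a regular ball.
\begin{enumerate}
\item[(i)] If $n=2$, or if $\Om$ has constant sectional curvature, there is $c=c(\Om)>0$ such that
$$
\delta(A)\ge c\,\min\bigl\{|\co(A)\setminus A|,|A|\bigr\}\qquad\text{for every measurable }A\subset\Om.
$$
\item[(ii)] In all other cases, for every $\alpha>1/2$ there are compact sets $A_j\subset\Om$ such that $\inf_j|A_j|>0$,
$0<\delta(A_j)\to0$, and $|\co(A_j)\setminus A_j|/\delta(A_j)^\alpha\to\infty$.
\end{enumerate}
\end{theorem}

The proofs in \cite{fjsharp,hst} begin by triangulating the convex hull, and we borrow this reduction for
Theorem \ref{thm:dichotomy}(i). Inside a simplex, however, \cite{hst} works with translates and homothetic copies, which are not available here.
We use instead a divergence identity for Riemannian barycentric coordinates in the sense of Karcher \cite{karcher}.
For Theorem \ref{thm:main} even the reduction is unavailable. Lytchak and Petrunin \cite{lp} showed that, for a generic metric in dimension $n\ge3$,
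Carath\'eodory's theorem fails and smooth convex hypersurfaces contain no geodesic segments.
The curvature obstruction that they found is also the one behind Theorem \ref{thm:dichotomy}(ii).

In Section \ref{sect:star} we apply Theorem \ref{thm:freiman} along geodesics, to show that $A$ is almost star-shaped
with respect to each of its points. From this we derive Theorem \ref{thm:dichotomy}(i) in Section \ref{sect:linear} and
Theorem \ref{thm:main} in Section \ref{sect:main}. Section \ref{sect:examples} contains the two constructions,
and two geometric lemmas are deferred to Appendix \ref{app}.

\section{Sections along geodesics: $A$ is almost star-shaped}\label{sect:star}

We write $c,C$ for positive constants that depend only on $\Om$ (and, in Section \ref{sect:main}, on $v$),
and $a\approx b$ when $ca\le b\le Ca$. Let $p$ be the center of $\Om$.
After rescaling the metric, we fix a concentric closed ball $\Om'$ of radius $R'\in(R,\pi/2)$ on which
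$\sec\le1$ and $\operatorname{inj}>2R'$. Every geodesic contained in $\Om'$ is minimizing: otherwise it would contain
a minimizing arc longer than $2R'$.
The maps $\gamma$ and $\log_xy:=\exp_x^{-1}y$ are smooth for $x,y\in\Om'$, and each $\log_x$ is bi-Lipschitz with a uniform constant.
In polar coordinates at a point of $\Om'$, the volume is $J(r,\theta)\,dr\,d\theta$ with $J\approx r^{n-1}$.

We shall use the geodesic homotheties
$$
h_{o,t}(x):=\exp_o(t\log_ox).
$$
For $t\in(0,1]$ the map $h_{o,t}=\gamma(o,\cdot\,;t)$ is injective, and its Jacobian is both $\approx t^n$ and $\ge1-C(1-t)$. Moreover,
\begin{equation}\label{eq:balls}
h_{o,t}\bigl(B_r(x)\bigr)\supset B_{ctr}\bigl(h_{o,t}(x)\bigr)\qquad\text{if }o\in\Om,\ B_r(x)\subset\Om.
\end{equation}
Given points $o_1,\dots,o_n$, we set
\begin{equation}\label{eq:Theta}
\Theta_x(s):=h_{o_n,1-s_n}\circ\dots\circ h_{o_1,1-s_1}(x),\qquad\text{so that}\quad
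\Theta_x(0)=x,\quad\partial_{s_i}\Theta_x(0)=\log_xo_i.
\end{equation}
If $|A|\ge v$, then $\log_xA$ is not contained in the $c(v)$-neighborhood of a hyperplane.
Choosing the points one at a time, we therefore find, for each $x\in\Om$,
\begin{equation}\label{eq:frame}
o_1,\dots,o_n\in A\quad\text{with}\quad|\det(\log_xo_1,\dots,\log_xo_n)|\ge c(v).
\end{equation}

Suppose $|A|>0$, and let $V_1\subset V_2\subset\cdots$ be finite subsets of $A$ with dense union.
By \eqref{eq:Theta} and \eqref{eq:frame}, the convex set $K:=\bigcup_k\co(V_k)$ has an interior point $o$.
By \eqref{eq:balls}, each geodesic ray from $o$ meets $\overline K\setminus K$ at most once. Since $\overline K\supset\co(A)$, we get
\begin{equation}\label{eq:approx}
|\co(A)\setminus\co(V_k)|\to0.
\end{equation}
Approximating $A$ in measure by compact sets $A_k$ with $V_k\subset A_k\subset A$, we see that it is enough to prove
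Theorems \ref{thm:main} and \ref{thm:dichotomy}(i) for compact sets. From now on $A$ is compact and $|A|>0$.

We need a version of Theorem \ref{thm:freiman} adapted to polar coordinates.

\begin{lemma}\label{lemma:1d}
Let $E\subset[0,\infty)$ be compact with $0\in E$, let $G:=\frac12(E+E)\setminus E$, and let $d\mu=r^{n-1}dr$.
Then there is $a\in E$ such that $\mu(E\Delta[0,a])\le C\mu(G)$.
\end{lemma}

\begin{proof}
For each $t\in E$ with $t>0$, at least one of the following holds:
$$
\text{(a)}\ \ |E\cap[t/2,t]|\le2\,|G\cap[t/4,t]|,\qquad\quad
\text{(b)}\ \ |[t/2,t]\setminus E|\le2\,|G\cap[t/4,t]|.
$$
Indeed, if $E$ misses $[t/4,t/2]$, then $\frac12(E\cap[t/2,t])\subset G$, which gives (a).
Otherwise we apply Theorem \ref{thm:freiman} to $E\cap[t/4,t]$, whose convex hull contains $[t/2,t]$.

Let $t_0:=\max E$. As long as $t_k>0$ and (b) fails at $t_k$, set $t_{k+1}:=\max(E\cap[0,t_k/2])$.
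Let $a$ be the last $t_k$, or $a:=0$ if the process does not stop.
The set $E\setminus[0,a]$ is covered by the intervals $[t_k/2,t_k]$ with $t_k>a$, and (a) holds at each of these $t_k$.
The intervals $[t_k/4,t_k]$ overlap at most three times, and $r^{n-1}\approx t_k^{n-1}$ on each of them.
Hence $\mu(E\setminus[0,a])\le C\mu(G)$.

If $a>0$, let $H:=[0,a]\setminus E$. By (b), $\mu(H\cap[a/2,a])\le C\mu(G)$.
Since $0\in E$, we also have $H\cap[0,a/2]\subset G\cup\frac12H$. Thus $\mu(H)\le C\mu(G)+2^{-n}\mu(H)$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:star}
For every $o\in A$ there is a Borel set $S_o=\{\exp_o(r\theta):0\le r\le a(\theta)\}\subset\co(A)$ such that
$$
|A\Delta S_o|\le C\,\delta(A).
$$
\end{proposition}

\begin{proof}
For a unit vector $\theta\in T_oM$ let $E_\theta:=\{r\in[0,2R]:\exp_o(r\theta)\in A\}$.
If $r\in\frac12(E_\theta+E_\theta)$, then $\exp_o(r\theta)\in\Mid(A)$.
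Let $a(\theta)$ be the smallest minimizer of $a\mapsto\mu(E_\theta\Delta[0,a])$. It is a Borel function, and $a(\theta)\le\max E_\theta$.
Since $J\approx r^{n-1}$, it suffices to integrate the bound of Lemma \ref{lemma:1d} with respect to $\theta$.
\end{proof}

\section{The linear case: Proof of Theorem \ref{thm:dichotomy}(i)}\label{sect:linear}

Let $V\subset A$ be a finite set such that $P:=\co(V)$ has nonempty interior.
In constant curvature, $P$ is an ordinary polytope in a projective chart.
On a surface, two geodesics of $\Om$ meet at most once, so each maximal geodesic cuts $\Om$ into two convex parts
and, as in the plane, $P$ is a geodesic polygon with vertices in $V$.
In both cases, given $o\in V$, we can triangulate the facets of $P$ that do not contain $o$ and take cones from $o$.
This splits $P$ into convex geodesic simplices with disjoint interiors, with vertices in $V$, and with $o$ as a common vertex.

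We first show that the rays of $P$ issuing from $o$ are essentially either contained in $A$ or disjoint from it.
Then we use this for $n+1$ different points $o$.

\subsection*{Step 1: In a simplex, $A$ is close to a union of full rays}

Let $T$ be one of the simplices, with vertices $v_0=o,v_1,\dots,v_n$. As $T$ is convex,
$$
\delta(A\cap T)\le\delta_T:=|(\Mid(A)\setminus A)\cap T|.
$$
In polar coordinates at $v_i$, write $T=\{r\le b_i(\theta)\}$.
Proposition \ref{prop:star}, applied to $A\cap T$, gives sets $S_i=\{r\le a_i(\theta)\}\subset T$ with $|(A\cap T)\Delta S_i|\le C\delta_T$.

Let $w_i$ be the weights of Lemma \ref{lemma:weights}, and set $Y_i(x):=w_i(x)\log_xv_i$. Then
$$
\sum_{i=0}^nY_i=0,\qquad|\dv Y_i|\le C\qquad\text{on }T.
$$
In polar coordinates at $v_i$ we have $Y_i=-w_i\,r\,\partial_r$ and $w_i\approx1-r/b_i$. Therefore $J\dv Y_i=-\partial_r(w_irJ)$, and
$$
c\sum_{i=0}^n\int a_i^n\Bigl(1-\frac{a_i}{b_i}\Bigr)d\theta
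\le-\sum_{i=0}^n\int_{S_i}\dv Y_i
\le-\int_{A\cap T}\sum_{i=0}^n\dv Y_i+C\delta_T=C\delta_T.
$$
All terms on the left are nonnegative, and we keep the one with $i=0$.
Its integrand is at least $a_0^n/2$ where $a_0\le b_0/2$, and at least $c(b_0^n-a_0^n)$ elsewhere.
Hence, if $Z_T$ is the union of the full rays $\{0\le r\le b_0(\theta)\}$ for which $a_0(\theta)>b_0(\theta)/2$, then
$$
|(A\cap T)\Delta Z_T|\le C\delta_T.
$$

We now sum over the simplices. Let $f$ be the characteristic function of $A$.
The characteristic function of $\bigcup_TZ_T$ is invariant under $h_{o,t}$ almost everywhere in $P$, so
\begin{equation}\label{eq:invariance}
\int_P\bigl|f(h_{o,t}(x))-f(x)\bigr|\,dx\le C\,t^{-n}\delta(A)\qquad\forall\,o\in V,\ t\in(0,1].
\end{equation}

\subsection*{Step 2: $P$ is almost full or almost empty}

Take the points $o_0,\dots,o_n\in V$, the numbers $\tau_i$, and the chart given by Lemma \ref{lemma:chart}. Define $\Theta$ by \eqref{eq:Theta}.
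Let $\sigma>0$ be a small constant, and for $x\in P$ set $x':=h_{o_0,\sigma^2}(x)$.
In the chart we have $|x'|\le C\sigma^2$. So, with $\mathcal D:=\operatorname{diag}(\tau_1,\dots,\tau_n)$,
$$
|\Theta_{x'}(s)-\mathcal Ds|\le C\sigma^2,\qquad|D_s\Theta_{x'}(s)-\mathcal D|\le C\sigma\qquad\forall\,s\in[0,\sigma]^n.
$$
If $\sigma$ is small enough, $\Theta_{x'}$ is then bi-Lipschitz on $[0,\sigma]^n$,
and its image contains a coordinate ball $Q$ of radius $c\sigma$ which does not depend on $x$.

For fixed $s$, the map $x\mapsto\Theta_{x'}(s)$ is a composition of $n+1$ homotheties, each sending $P$ into itself with Jacobian at least $c$.
Hence \eqref{eq:invariance} gives
$$
\int_P\bigl|f(\Theta_{x'}(s))-f(x)\bigr|\,dx\le C\delta(A).
$$
We integrate in $s$ and, for each $x$, change variables to $z=\Theta_{x'}(s)$.
This shows that the average of $\int_P|f(z)-f(x)|\,dx$ over $z\in Q$, with respect to the Lebesgue measure of the chart, is at most $C\delta(A)$.
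Since $f(z)\in\{0,1\}$,
$$
\min\bigl\{|P\setminus A|,|A\cap P|\bigr\}\le C\delta(A).
$$
Taking $V=V_k$ and using \eqref{eq:approx}, we obtain Theorem \ref{thm:dichotomy}(i).\qed

\section{The general case: Proof of Theorem \ref{thm:main}}\label{sect:main}

Let $\delta$ be any number larger than $\delta(A)$. We work at the scale
$$
\ell:=(\Lambda\delta)^{1/(n+1)},
$$
where $\Lambda\ge1$ is a constant to be chosen in Step 4-b. Until then, no constant depends on $\Lambda$.
We may assume that $\ell$ is small, since otherwise the theorem is trivial.

The plan is as follows. In Step 1 we show that $A$ almost contains a cone at each of its points.
In Step 2 we prove that, at scale $\ell$ and in normal coordinates, $A$ is close to a Euclidean convex set.
It follows, in Step 3, that a mollification of $A$ is almost log-concave, so that one of its level sets is a smooth, almost convex domain $E$.
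The curvature of $\partial E$ may be negative of order one in a few places. In Step 4 we compensate for this with a potential
generated by the exceptional set, and enclose $A$ in a convex set lying within $C\ell$ of it.
Step 5 converts this into a volume estimate.

\subsection*{Step 1: $A$ almost satisfies an interior cone condition}

\subsubsection*{Step 1-a: $A$ almost contains a ball}

There is $\rho\ge c$ such that the points given by \eqref{eq:frame} at $x\in\Om$ satisfy \eqref{eq:frame},
with half the constant, at all points of $B_{3\rho}(x)\subset\Om'$.
Cover $\Om$ with at most $C$ balls $B_\rho(x_j)$, $x_j\in\Om$, and fix such an $n$-tuple for each $j$.
There is $\sigma\in[c,1/2]$ such that, for $x\in B_{2\rho}(x_j)$, the map $\Theta_x$ built from the $j$th tuple is uniformly bi-Lipschitz on $[-\sigma,\sigma]^n$.
With $o$ running over all the selected points, define the exceptional set
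\begin{equation}\label{eq:N}
N:=\bigl(\Mid(A)\setminus A\bigr)\cup\bigcup_o(A\Delta S_o),\qquad|N|\le C\delta.
\end{equation}

Since $h_{o,t}(S_o)\subset S_o$, we have $|\{x\in A:h_{o,t}(x)\notin A\}|\le C\delta$ for $t\in[1/2,1]$.
Consequently $|\{x\in A:\Theta_x(s)\notin A\}|\le C\delta$ for each $s\in[0,\sigma]^n$.
Choose $j$ with $|A\cap B_\rho(x_j)|\ge c$. By Fubini's Theorem, there is $x\in A\cap B_\rho(x_j)$
such that $\Theta_x(s)\in A$ for all $s\in[0,\sigma]^n$ outside a set of measure $C\delta$.
We obtain a ball
\begin{equation}\label{eq:core}
B_{r_0}(q)\subset\co(A),\qquad r_0\ge c,\qquad|B_{r_0}(q)\setminus A|\le C\delta.
\end{equation}

\subsubsection*{Step 1-b: Cones and segments}

For $a\in A$, the set $h_{a,t}(B_{r_0}(q))\setminus A$ is contained in $h_{a,t}(B_{r_0}(q)\setminus S_a)\cup(S_a\setminus A)$.
By \eqref{eq:balls}, \eqref{eq:core} and Proposition \ref{prop:star}, there is $c_1>0$ such that
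\begin{equation}\label{eq:cone}
\bigl|B_{c_1t}\bigl(h_{a,t}(q)\bigr)\setminus A\bigr|\le C\delta\qquad\forall\,a\in A,\ t\in(0,1].
\end{equation}
Taking $t=2\ell/c_1$, we find a constant $b\ge2$ such that
\begin{equation}\label{eq:b}
d(x,A)\le\ell\quad\Longrightarrow\quad\exists\,y:\quad B_{2\ell}(y)\subset B_{b\ell}(x),\quad|B_{2\ell}(y)\setminus A|\le C\delta.
\end{equation}
We also claim that
\begin{equation}\label{eq:segments}
d\bigl(\gamma(a,a';t),A\bigr)\le C\delta^{1/n}\qquad\forall\,a,a'\in A,\ t\in[0,1].
\end{equation}
By symmetry we may take $t\ge1/2$. By \eqref{eq:cone}, $|S_a\cap B_r(a')|\ge cr^n-C\delta$ for $r\le1$.
Applying $h_{a,t}$, we get $|S_a\cap B_{Cr}(\gamma(a,a';t))|\ge cr^n-C\delta$.
This exceeds $|S_a\setminus A|$ when $r$ is a large multiple of $\delta^{1/n}$, which proves \eqref{eq:segments}.

\subsection*{Step 2: At scale $\ell$, $A$ is close to a Euclidean convex set}

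Define
\begin{equation}\label{eq:e}
e(x):=\ell+\ell^{-n-1}\,|N\cap B_{3b\ell}(x)|,
\end{equation}
and note that $e\le C$ by \eqref{eq:N}.
Fix $x$ with $d(x,A)\le\ell$. In this step we use normal coordinates at $x$ and their Lebesgue measure, and we write $B:=B_{b\ell}(x)$.
We show that there is a Euclidean convex set $K_x\subset B$, possibly empty, such that
\begin{equation}\label{eq:local}
|(A\cap B)\Delta K_x|\le C\,\ell^{n+1}e(x).
\end{equation}

The Christoffel symbols are $O(\ell)$ on $B_{4b\ell}(x)$. Hence, for $z\in B$, the geodesic reflection
$\iota_z(y):=\exp_z(-\log_zy)$ has Jacobian in $[1/2,2]$ and satisfies
\begin{equation}\label{eq:reflection}
|\iota_z(y)-(2z-y)|\le C_0\ell^3\qquad\text{for }y\in B_{(b+1)\ell}(x).
\end{equation}
Set $\varrho:=2C_0\ell^3$, let $Q_y$ be the Euclidean ball with center $y$ and radius $\varrho$, and let $f$ be the characteristic function of $A$.

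\subsubsection*{Step 2-a: $f$ oscillates little at scale $\varrho$}

Choose $j$ with $d(x,x_j)\le\rho+\ell$, and let $o$ belong to the $j$th tuple. By \eqref{eq:frame}, $d(x,o)\ge c$.
So the rays from $o$ that meet $B_{2b\ell}(x)$ have angular measure at most $C\ell^{n-1}$.
On each ray, the characteristic functions of $S_o$ and $h_{o,1-s}^{-1}(S_o)$ differ only on an interval of length $C|s|$.
Since $A\Delta S_o\subset N$, for $|s|\le C\varrho$ we get
$$
\int_{B_{2b\ell}(x)}\bigl|f(h_{o,1-s}(y))-f(y)\bigr|\,dy\le C\varrho\,\ell^{n-1}+C\,|N\cap B_{3b\ell}(x)|\le C\ell^{n+1}e(x).
$$
These maps move points by $O(\ell^3)$ and have Jacobian close to $1$. Composing $n$ of them, we obtain the same bound for
$\int_B|f(\Theta_y(s))-f(y)|\,dy$ when $s\in[-C\varrho,C\varrho]^n$.
The image of this cube under $\Theta_y$ contains $Q_y$, so averaging in $s$ gives
\begin{equation}\label{eq:osc}
\int_B\frac1{|Q_y|}\int_{Q_y}|f(z)-f(y)|\,dz\,dy\le C\ell^{n+1}e(x).
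\end{equation}

\subsubsection*{Step 2-b: From geodesic midpoints to Euclidean midpoints}

Let
$$
A^*:=\bigl\{y\in B:|Q_y\setminus A|\le2^{-n-2}|Q_y|\bigr\}.
$$
By \eqref{eq:osc} and Chebyshev's inequality, $|A^*\Delta(A\cap B)|\le C\ell^{n+1}e(x)$.

Let $y,y'\in A^*$ and $z:=(y+y')/2$. By \eqref{eq:reflection}, $\iota_z$ maps the Euclidean ball with center $y$ and radius $\varrho/2$ into $Q_{y'}$.
This ball has measure $2^{-n}|Q_y|$, while its points $w$ with $w\notin A$ or $\iota_z(w)\notin A$ have measure at most $3\cdot2^{-n-2}|Q_y|$.
So there is $w\in A$ with $\iota_z(w)\in A$, that is, $z\in\Mid(A)$. Therefore
$$
\bigl|\tfrac12(A^*+A^*)\setminus A^*\bigr|\le|N\cap B|+|(A\cap B)\setminus A^*|\le C\ell^{n+1}e(x).
$$
We now apply to $A^*$ the Euclidean case of Theorem \ref{thm:dichotomy}(i), that is, the theorem of \cite{hst}, which is scale invariant.
It gives \eqref{eq:local} with either $K_x=\co(A^*)$ (the Euclidean hull) or $K_x=\emptyset$.

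\subsection*{Step 3: $A$ is close to a smooth, almost convex domain}

\subsubsection*{Step 3-a: A mollification of $A$ is almost log-concave}

Let $\varphi(s):=c_n\exp(-1/(1-s))$ for $s<1$ and $\varphi(s):=0$ for $s\ge1$, with $c_n$ such that $\int_{\R^n}\varphi(|z|^2)\,dz=1$.
We use a Riemannian convolution, as in \cite{gw}:
$$
F(y):=\ell^{-n}\int_A\varphi\bigl(d(y,z)^2/\ell^2\bigr)\,dz.
$$
This function is smooth, it vanishes where $d(\cdot,A)\ge\ell$, and $|\nabla^kF|\le C\ell^{-k}$ for $k\le2$.

Fix $x$ with $F(x)>0$. In normal coordinates at $x$, let $F_0$ be the Euclidean convolution of the characteristic function of $K_x$
with $\ell^{-n}\varphi(|\cdot|^2/\ell^2)$.
At the origin, $d(\cdot,z)^2$ has value $|z|^2$, gradient $-2z$ and Hessian $2\,\mathrm{Id}+O(|z|^2)$.
The volume density is $1+O(|z|^2)$. Together with \eqref{eq:local}, this gives
\begin{equation}\label{eq:FF0}
|\partial^k(F-F_0)(0)|\le C\ell^{-k}\bigl(\ell^2+\ell\,e(x)\bigr)\le C\ell^{1-k}e(x),\qquad k=0,1,2.
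\end{equation}
By Pr\'ekopa's theorem \cite{prekopa}, a convolution of log-concave functions is log-concave. Hence $F_0\,\partial^2F_0\le\partial F_0\otimes\partial F_0$.
As the Christoffel symbols vanish at the origin, \eqref{eq:FF0} yields
$F\Hess F-dF\otimes dF\le C\ell^{-1}e\,g$ at $x$. In terms of $G:=-\ell\log F$,
\begin{equation}\label{eq:HessG}
\Hess G\ge-C\,F^{-2}\,e\,g\qquad\text{on }\{F>0\}.
\end{equation}

\subsubsection*{Step 3-b: Choice of a level set}

Let $L_0\ge1$ be such that moving each endpoint of a segment of $\Om'$ by at most $s$ moves each of its points by at most $L_0s$.
Recall that $\delta\le\ell^{n+1}$.

By \eqref{eq:cone} with $t$ a small multiple of $\ell$, we have $F\ge c$ on $A$.
Since $|\nabla F|\le C/\ell$, there are constants $\e_0,\tau\in(0,1/2)$ such that $F\ge\e_0$ where $d(\cdot,A)\le\tau\ell$.
On the other hand, $F\le1-c+C\ell^2$ where $d(\cdot,A)\ge\tau\ell/(2L_0)$. So, for a constant $\e_1\in(0,1/2)$, the compact set
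$$
E:=\{F\ge1-\e_1\}
$$
lies within $\tau\ell/(2L_0)$ of $A$. Since $\delta^{1/n}\le\ell^{1+1/n}$, it follows from \eqref{eq:segments} that
\begin{equation}\label{eq:chords}
\text{segments with endpoints in $E$ lie within $\tau\ell$ of $A$, and hence in $\{F\ge\e_0\}$.}
\end{equation}
The points $y$ in \eqref{eq:b} satisfy $F(y)\ge1-C\ell$, so they belong to $E$. Thus, with $D:=d(\cdot,E)$,
\begin{equation}\label{eq:AE}
D\le b\ell\qquad\text{on }A.
\end{equation}

\subsubsection*{Step 3-c: The geometry of $E$}

We claim that
\begin{equation}\label{eq:gradG}
|\nabla G|\ge c\qquad\text{on }\{\e_0\le F\le1-\e_1\}.
\end{equation}
Let $x$ be in this set, let $F_0$ be as in Step 3-a, and let $y$ be given by \eqref{eq:b}.
By \eqref{eq:FF0} and \eqref{eq:local}, we have $\e_0/2\le F_0(0)\le1-\e_1/2$ and $F_0(y)\ge1-C\ell$.
Since $\log F_0$ is concave and $|y|\le b\ell$, we get $|\partial F_0(0)|\ge c/\ell$. Now \eqref{eq:FF0} gives $|\nabla F(x)|\ge c/\ell$, as claimed.

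In particular $\partial E$ is a smooth hypersurface. By \eqref{eq:HessG} and \eqref{eq:gradG}, its second fundamental form
(with the sign for which balls are positively curved) satisfies
\begin{equation}\label{eq:II}
\mathrm{II}_x\ge-C_1\,e(x)\,g\qquad\forall\,x\in\partial E.
\end{equation}
Moreover,
\begin{equation}\label{eq:midE}
D\bigl(\gamma(y,y';\tfrac12)\bigr)\le C\,d(y,y')^2\qquad\forall\,y,y'\in E.
\end{equation}
Indeed, by \eqref{eq:chords} and \eqref{eq:HessG}, the value of $G$ at the midpoint exceeds its value on $\partial E$ by at most $Cd(y,y')^2$.
If the midpoint is not in $E$, then by \eqref{eq:gradG} the steepest descent curve of $G$ starting there reaches $E$ within length $Cd(y,y')^2$.

\subsection*{Step 4: $A$ is contained in a convex set within distance $C\ell$}

\subsubsection*{Step 4-a: The distance function from $E$}

Let $\rho_0>0$ be a small constant, and let $0<D(x)<\rho_0$.
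Suppose that $x$ has two nearest points in $E$, at distance $L>0$ from each other, and let $z$ be their midpoint.
Since $\Hess d(x,\cdot)^2\ge g$ near $x$, we have $d(x,z)^2\le D(x)^2-L^2/8$. So, by \eqref{eq:midE},
$$
D(x)\le d(x,z)+CL^2\le D(x)-\frac{L^2}{16D(x)}+CL^2,
$$
which is impossible for small $\rho_0$. Hence $x$ has a unique nearest point $\bar x\in\partial E$, and $\bar x$ depends continuously on $x$.

Along the normal geodesic from $\bar x$, the shape operators of the parallel hypersurfaces solve $S'+S^2+\mathcal R=0$,
where the curvature term satisfies $\mathcal R\le1$. By \eqref{eq:II}, $S(0)\ge-\zeta$ with $\zeta:=C_1e(\bar x)\le C$.
The Riccati comparison theorem \cite{eh} states that $S(t)$ exists and satisfies $S(t)\ge-\tan(t+\arctan\zeta)$ as long as $t+\arctan\zeta<\pi/2$.
We take $\rho_0$ so small that $\cos t-\zeta\sin t\ge1/2$ on $[0,\rho_0]$.
Then there are no focal points within distance $\rho_0$, so $D$ is smooth on $\{0<D<\rho_0\}$. Also,
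$$
\cos t\,\tan(t+\arctan\zeta)=\sin t+\frac{\zeta}{\cos t-\zeta\sin t}\le\sin t+2\zeta.
$$
Let $\psi:=\sin(\min\{D,\pi/2\})$ and $C_2:=2C_1$. Since $\Hess\psi=\cos D\,\Hess D-\sin D\;dD\otimes dD$, we conclude that
\begin{equation}\label{eq:psi}
\Hess\psi+\psi\,g\ge-C_2\,e(\bar x)\,g\qquad\text{at every $x$ with }0<D(x)<\rho_0.
\end{equation}

\subsubsection*{Step 4-b: Compensating for the exceptional set}

Define the constants
$$
C_3:=C_2+1,\qquad\beta:=\frac{C_3+b+2}{\cos R'},\qquad\Gamma:=\max\{3b,\ 2L_0\beta+b+1\},
$$
none of which depends on $\Lambda$. Set $\lambda:=\Gamma\ell$ and, for $x\in\Om'$,
$$
W(x):=20\,C_2\,\lambda\,\ell^{-n-1}\int_Nk_y(x)\,dy,\qquad k_y(x):=\sqrt{\lambda^2+d(x,y)^2}.
$$
Writing $d$ for $d(\cdot,y)$, we have $\Hess(d^2/2)\ge(1-Cd^2)g$, and therefore
$$
\Hess k_y\ge\frac1{k_y}\Bigl(\frac{\lambda^2}{k_y^2}-Cd^2\Bigr)g.
$$
The right-hand side is at least $-Cg$ on all of $\Om'$, and at least $g/(20\lambda)$ where $d\le2\lambda$.
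Since $|N|\le C\ell^{n+1}/\Lambda$, we get
$$
0\le W\le\frac{C\ell}\Lambda,\qquad\Hess W(x)\ge\Bigl(C_2\,\ell^{-n-1}|N\cap B_{2\lambda}(x)|-\frac{C\ell}\Lambda\Bigr)g.
$$
We now fix $\Lambda$ so that $C/\Lambda\le1$ in both inequalities.

If $0<D(x)\le\lambda$, then $B_{3b\ell}(\bar x)\subset B_{2\lambda}(x)$.
So \eqref{eq:psi} and \eqref{eq:e} give $\Hess(\psi+W)+\psi g\ge-C_3\ell\,g$ at $x$.
Also, by the Hessian comparison theorem, $w:=\cos d(p,\cdot)$ satisfies $\Hess w+wg\le0$ on $\Om'$. Hence
\begin{equation}\label{eq:u}
u:=\psi+W+C_3\ell-\beta\ell\,w\qquad\text{satisfies}\qquad\Hess u+u\,g\ge0\quad\text{on }\{0<D\le\lambda\}.
\end{equation}

\subsubsection*{Step 4-c: The set $U:=\{x\in\Om':u(x)\le0\}$ is convex}

By the choice of $\beta$, we have $u<0$ where $D\le b\ell$. In particular $A\subset U$, by \eqref{eq:AE}.
On $U$ we have $\psi\le\beta\ell$, and so $D\le2\beta\ell$.

Consider a unit speed segment with endpoints in $U$. It lies within $2L_0\beta\ell$ of a segment with endpoints in $E$.
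By \eqref{eq:chords} and \eqref{eq:AE}, $D\le\lambda$ along it.
Suppose that $u>0$ on some maximal subinterval, which we call $(0,L)$. Then $L\le2R'<\pi$, $u$ vanishes at $0$ and $L$, and $D>0$ on $[0,L]$.
By \eqref{eq:u},
\begin{equation}\label{eq:sturm}
0\le\int_0^L(u''+u)\sin\frac{\pi s}L\,ds=\Bigl(1-\frac{\pi^2}{L^2}\Bigr)\int_0^Lu\,\sin\frac{\pi s}L\,ds<0,
\end{equation}
a contradiction. So $U$ is convex and contains $\co(A)$. As $E$ lies within $\ell$ of $A$, we have proved that
\begin{equation}\label{eq:hausdorff}
d(x,A)\le(2\beta+1)\,\ell\qquad\forall\,x\in\co(A).
\end{equation}

\subsection*{Step 5: The volume estimate}

Let $t:=\bigl(L_0(2\beta+1)+1\bigr)\ell/c_1$.
Given $x\in\co(A)$, let $a$ be a nearest point of $A$, and set $z:=h_{q,1-t}(x)=h_{x,t}(q)$.
By \eqref{eq:hausdorff}, $B_\ell(z)\subset B_{c_1t}(h_{a,t}(q))$. So \eqref{eq:cone} gives
$$
|B_\ell(z)\setminus A|\le C\delta\le C\ell\,|B_\ell(z)|.
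$$
The reflection $\iota_z$ maps $B_\ell(z)$ onto itself with Jacobian close to $1$. Thus it sends some point of $A$ into $A$, and $z\in\Mid(A)$.
This shows that $h_{q,1-t}(\co(A))\subset\Mid(A)$, whence
$$
(1-Ct)\,|\co(A)|\le|A|+\delta.
$$
Therefore $|\co(A)\setminus A|\le C\ell\le C\delta^{1/(n+1)}$. Letting $\delta\downarrow\delta(A)$ proves Theorem \ref{thm:main}.\qed

\section{The examples: Proofs of Theorems \ref{thm:example} and \ref{thm:dichotomy}(ii)}\label{sect:examples}

In both constructions $|\co(A)\setminus A|>0$, so the deficit is positive by Theorem \ref{thm:main}.
The first example is a convex set with an edge, which we bend slightly inwards.
Curvature confines the new midpoints to a thin tube around the edge, while the convex hull changes along a large part of the boundary.

\begin{proof}[Proof of Theorem \ref{thm:example}]
Write the points of $\R^n$ as $(x,y)$, with $x\in\R$ and $y=(y_1,y')\in\R\times\R^{n-2}$. Consider the complete warped product
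$$
g:=|dy|^2+f(y)^2dx^2,\qquad f(y):=\exp\bigl((|y'|^2-y_1^2)/2\bigr).
$$
Along a geodesic, $m:=f^2\dot x$ is constant, and
\begin{equation}\label{eq:geod}
\ddot y=k\,(-y_1,y'),\qquad\ddot x=-2\dot x\,\langle(-y_1,y'),\dot y\rangle,\qquad k:=f^2\dot x^2.
\end{equation}
In particular, the axis $\{y=0\}$ and the straight lines in each slice $\{x=\mathrm{const}\}$ are geodesics.
Let $\Om$ be a regular ball about the origin, of radius $R\le1$, and let $a:=R/2$. Then $\Om\supset\{|x|\le a,\ |y|\le a\}$. For small $\e>0$, set
$$
\Phi:=|y'|-y_1+\e\,(a^2-x^2+|y|^2),\qquad A_\e:=\Om\cap\{|x|\le a\}\cap\{\Phi\le0\}.
$$
Clearly $|A_\e|\ge c$, and $y_1\ge0$ on $A_\e$.

\textit{Step 1: $\delta(A_\e)\le C\e^{n-1}$.}
Consider a segment with endpoints in $A_\e$, parametrized by $[-1,1]$, and let $h(t)$ be the value of $\Phi$ along it.
Since $x$ is monotone, $|x|\le a$ on the segment.
Since $\ddot y_1=-ky_1$ with $0\le k\le R^2\le1$, the argument in \eqref{eq:sturm} applied to $-y_1$ shows that $y_1\ge0$ on the segment.
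By \eqref{eq:geod}, in the sense of distributions,
\begin{align*}
(|y'|-y_1)''&\ge k\,(|y'|+y_1)\ge k\,|y|,\\
(|y|^2-x^2)''&\ge2|\dot y|^2-C\dot x^2-C|\dot x||\dot y|\ge-C\dot x^2.
\end{align*}
Since $k\approx\dot x^2\approx m^2$, we get $h''\ge m^2(c|y|-C\e)$.
Suppose that the midpoint is not in $A_\e$. Then $h(0)>0$, and
$$
0>h(1)+h(-1)-2h(0)\ge m^2\int_{-1}^1(1-|t|)\,\bigl(c|y(t)|-C\e\bigr)\,dt.
$$
Thus $\int_{-1}^1(1-|t|)|y(t)|\,dt\le C\e$. Because $|\ddot y|\le|y|$, this gives $|y(t)+y(-t)-2y(0)|\le C\e$ for $t\in[0,1]$.
Averaging over $t\in[0,1/2]$, we find $|y(0)|\le C\e$. Hence $\Mid(A_\e)\setminus A_\e\subset\Om\cap\{|y|\le C\e\}$, as required.

\textit{Step 2: $|\co(A_\e)\setminus A_\e|\ge c\,\e$.}
The points $(\pm a,0)$ belong to $A_\e$, so $(x,0)\in\co(A_\e)$ for $|x|\le a$.
Fix $|x|\le a/2$, let $b:=\sqrt{a^2-x^2}$, and let $\theta=(\theta_1,\theta')$ be a unit vector with
$$
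2\e b\le\theta_1-|\theta'|<\tfrac52\,\e b.
$$
These vectors have spherical measure at least $c\e$. We have
$$
\Phi(x,s\theta)=s\bigl[\e(s+b^2/s)-(\theta_1-|\theta'|)\bigr].
$$
So $(x,b\theta)\in A_\e$, whereas $(x,s\theta)\notin A_\e$ for $0<s\le b/2$.
The latter points lie on the segment from $(x,0)$ to $(x,b\theta)$, hence in $\co(A_\e)$.
Integrating in $s$, $\theta$ and $x$ completes the proof.
\end{proof}

For the second example we build a convex hypersurface whose smallest principal curvature almost vanishes near a point.
When the ambient curvature is not constant, the Codazzi equation forces the corresponding principal direction to turn, so that geodesics cannot follow it.

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}(ii)]
Suppose that, at every interior point of $\Om$ and for every unit vector $e_1$, the Jacobi operator $\Rm(\cdot,e_1)e_1$ were a multiple of the identity on $e_1^\perp$.
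Then the curvature would be pointwise isotropic, and hence constant by Schur's lemma.
So there are an interior point $q$ and orthonormal vectors $e_1,e_2,\nu\in T_qM$ with
\begin{equation}\label{eq:offdiag}
\langle\Rm(e_2,e_1)e_1,\nu\rangle\ne0.
\end{equation}
Let $r:=d(q,\cdot)$, and fix an even integer $k\ge4$. In this proof constants may depend on $k$.

\textit{Step 1: the hypersurface.}
There is a smooth hypersurface $\Sigma$ through $q$ with the following properties: its normal at $q$ is $\nu$; its principal curvatures at $q$ are $0,1,\dots,1$,
with $e_1$ the null direction; and its smallest principal curvature is
$$
\kappa_1=r^k+O(r^{k+1}).
$$
To see this, use normal coordinates with $\nu=e_n$, and look for $\Sigma$ as a graph $x_n=u(x')$.
Near the prescribed $2$-jet, $\kappa_1$ is a smooth function of $(x',u,Du,D^2u)$, with nonzero derivative with respect to $u_{11}$.
So the equation $\kappa_1=|x'|^k$ expresses $u_{11}$ as a smooth function of the other variables.
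We replace this function by its Taylor polynomial of degree $k$, and solve by the Cauchy--Kovalevskaya theorem with
$u=-\frac12(x_2^2+\dots+x_{n-1}^2)$ and $u_1=0$ on $\{x_1=0\}$.

Let $\Phi$ be the signed distance from $\Sigma$, with $\nabla\Phi(q)=\nu$. Then $\nabla\Phi$ lies in the kernel of $\Hess\Phi$.
Since $\kappa_1\ge0$ near $q$, we have there
\begin{equation}\label{eq:HessPhi}
\Hess\Phi\ge-C|\Phi|\,g.
\end{equation}

\textit{Step 2: geodesics leave $\Sigma$ at fourth order.}
Let $S$ be the shape operator of $\Sigma$, and let $X$ be the unit vector field on $\Sigma$ with $SX=\kappa_1X$ and $X(q)=e_1$.
Let $\xi:=\nabla_XX(q)\perp e_1$, where $\nabla$ is the connection of $\Sigma$.
At $q$ we have $(\nabla_YS)X=-S\nabla_YX$ for every $Y$. Hence
$$
\langle(\nabla_{e_2}S)e_1,e_1\rangle=0,\qquad\langle(\nabla_{e_1}S)e_2,e_1\rangle=-\langle S\xi,e_2\rangle.
$$
By the Codazzi equation and \eqref{eq:offdiag}, these two numbers are different. So $\xi\ne0$.

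Let $\sigma(t)$ be the geodesic of $\Sigma$ with $\dot\sigma(0)=e_1$. In a parallel frame, $\dot\sigma=X-t\xi+O(t^2)$,
and so $\langle S\dot\sigma,\dot\sigma\rangle=|\xi|^2t^2+O(t^3)$.
This is the acceleration of $\sigma$ in $M$, in the direction $-\nabla\Phi$.
Integrating twice in normal coordinates, we find $\sigma(t)=te_1-\frac1{12}|\xi|^2t^4\nu+O(t^5)$. Therefore
\begin{equation}\label{eq:fourth}
\Phi\bigl(\exp_q(te_1)\bigr)=\tfrac1{12}|\xi|^2t^4+O(t^5).
\end{equation}

For a small fixed $r_0>0$ and for $\eta\to0$, we now define
$$
\Phi_\eta:=\Phi-\eta r^2,\qquad A_\eta:=\{\Phi_\eta\le0\}\cap\overline B_{r_0}(q),
$$
so that $|A_\eta|\ge c$.

\textit{Step 3: $\delta(A_\eta)\le C\eta^2$.}
Consider a unit speed segment, parametrized by $[-L,L]$, whose endpoints are in $A_\eta$ and whose midpoint is not.
Let $h(t)$ be the value of $\Phi_\eta$ along it, so that $h(\pm L)\le0<h(0)$.
At a maximum point of $h$ we have $h'=0$ and $h''\le0$.
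The only unit vectors $Y\in T_qM$ with $d\Phi(Y)=0$ and $\Hess\Phi(Y,Y)\le0$ are $\pm e_1$.
So, if $r_0$ and $\eta$ are small, the velocity is close to $\pm e_1$ at the maximum point, and hence along the whole segment.
By \eqref{eq:fourth} and continuity, $h''''\ge c$ on $[-L,L]$. By \eqref{eq:HessPhi}, $h''(0)\ge-C(h(0)+\eta)$. Thus
$$
0\ge h(L)+h(-L)\ge2h(0)-C\bigl(h(0)+\eta\bigr)L^2+cL^4.
$$
Since $L\le r_0$ is small, we get $h(0)\le C\eta L^2-cL^4\le C\eta^2$.
So $\Mid(A_\eta)\setminus A_\eta$ is contained in $\{0<\Phi_\eta\le C\eta^2\}\cap\overline B_{r_0}(q)$, which has volume at most $C\eta^2$.

\textit{Step 4: $|\co(A_\eta)\setminus A_\eta|\ge c\,\eta^{1+(n+1)/k}$.}
Let $\rho:=c'\eta^{1/k}$ with $c'$ small, and let $\Psi:=\Phi-\eta r^2/2$. We claim that
\begin{equation}\label{eq:barrier}
B_\rho(q)\cap\{\Psi<\eta\rho^2/2\}\subset\co(A_\eta).
\end{equation}
If not, the infimum $s$ of $\Psi$ over $B_\rho(q)\setminus\co(A_\eta)$ is less than $\eta\rho^2/2$.
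Let $y$ be a limit point of a minimizing sequence.
Outside $A_\eta$ we have $\Psi>\eta r^2/2$. Hence $r(y)<\rho$ and $0\le\Phi(y)\le\eta\rho^2$.

Transport $X$ to $y$ along the normal geodesic from $\Sigma$, and add a multiple of $\nabla\Phi$ to obtain a vector $Z$ with $d\Psi(Z)=0$ and $|Z|\ge1$.
Adding this multiple does not change the value of $\Hess\Phi$, so
$$
\Hess\Psi(Z,Z)\le C\rho^k+C\eta\rho^2-\eta/2<0.
$$
Thus a short geodesic through $y$ with direction $Z$ has both endpoints in the open set $B_\rho(q)\cap\{\Psi<s\}$, which is contained in $\co(A_\eta)$.
By \eqref{eq:balls}, $y$ is an interior point of $\co(A_\eta)$. This contradiction proves \eqref{eq:barrier}.

It follows that $\co(A_\eta)\setminus A_\eta$ contains $B_\rho(q)\cap\{\eta r^2<\Phi<\eta(r^2+\rho^2)/2\}$, which has volume at least $c\,\eta\rho^{n+1}$.
Given $\alpha>1/2$, it remains to choose $k$ with $1+(n+1)/k<2\alpha$.
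\end{proof}

\appendix

\section{Technical results}\label{app}

Here we assume that $n=2$ or that $\Om$ has constant curvature. The point of both lemmas is that the constants do not depend on the shape of the simplex or polytope.

If $\Om$ has constant curvature $K$, it is isometric to a ball of the model space, and we use the projective chart centered at $p$.
Let $\operatorname{sn}$ solve $\operatorname{sn}''+K\operatorname{sn}=0$ with $\operatorname{sn}(0)=0$ and $\operatorname{sn}'(0)=1$.
Put $m(x):=\sqrt{1+K|x|^2}$ and $\sigma_t:=\operatorname{sn}(t\,d(x,y))/\operatorname{sn}(d(x,y))$. Then
\begin{equation}\label{eq:projective}
\gamma(x,y;t)=x+\tau(x,y,t)\,(y-x),\qquad\tau=\frac{\sigma_t\,m(x)}{\sigma_{1-t}\,m(y)+\sigma_t\,m(x)}.
\end{equation}
The function $\tau$ is smooth on $\Om\times\Om\times[0,1]$, and $1-\tau\approx1-t$.
Also $\log_xy=\tau_*(x,y)(y-x)$, where $\tau_*:=\partial_t\tau|_{t=0}$ is smooth and positive.

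\begin{lemma}\label{lemma:weights}
Let $T\subset\Om$ be a geodesic simplex with nonempty interior and vertices $v_0,\dots,v_n$, and let $X_i(x):=\log_xv_i$.
There are smooth functions $w_0,\dots,w_n$ on $T$ such that
$$
\sum_iw_iX_i=0,\qquad|\dv(w_iX_i)|\le C,
$$
and $w_i(\gamma(v_i,y;t))\approx1-t$ for all $t\in[0,1]$ and all $y$ in the face opposite to $v_i$.
\end{lemma}

\begin{proof}
Let $H_i$ be the Hessian of $d(v_i,\cdot)^2/2$, seen as an operator, so that $\nabla_YX_i=-H_iY$. In particular $|\dv X_i|\le C$.
For the divergence bound it is therefore enough to check that $w_i$ and $dw_i(X_i)$ are bounded.

\textit{Case 1: constant curvature.}
Let $\lambda_i$ be the affine barycentric coordinates of $T$ in the projective chart, and set $w_i(x):=\lambda_i(x)/\tau_*(x,v_i)$.
All the assertions follow from \eqref{eq:projective} and the identities $\sum_i\lambda_i(x)(v_i-x)=0$ and $d\lambda_i(v_i-x)=1-\lambda_i(x)$.

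\textit{Case 2: $n=2$.}
Let $\omega$ be the area form, and set $\Delta(x;y,z):=|\omega(\log_xy,\log_xz)|$.
We first show that $\Delta$ is symmetric in its three arguments, up to constant factors.
For $x\ne y$, write $\Delta(x;y,z)=d(x,y)\,\alpha(z)$ and $\Delta(y;x,z)=d(x,y)\,\beta(z)$.
Here $\alpha(z)$ is the distance of $\log_xz$ from the line $\R\log_xy$, and $\beta$ is the analogous Lipschitz function at $y$.
We need $\beta\le C\alpha$, and this is trivial unless $\alpha(z)$ is small.
In that case let $z'$ be the image under $\exp_x$ of the projection of $\log_xz$ onto the line.
Then $d(z,z')\le C\alpha(z)$, and $x,y,z'$ lie on one geodesic of $\Om'$. Hence $\beta(z')=0$ and $\beta(z)\le C\alpha(z)$.

Let $\Delta_T:=\Delta(v_0;v_1,v_2)$, and for each cyclic permutation $(i,j,k)$ of $(0,1,2)$ set
$$
w_i:=\omega(X_j,X_k)/\Delta_T.
$$
The identity $\sum_iw_iX_i=0$ holds for any three vectors in a plane.
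Let $y=\gamma(v_j,v_k;s)$ with $s>0$, and let $x=\gamma(v_i,y;t)$.
By the symmetry just proved, and because $\Delta$ is linear along geodesics issuing from its first argument,
\begin{align*}
s\,\Delta(v_j;v_k,x)=\Delta(v_j;y,x)&\approx\Delta(y;x,v_j)=(1-t)\,\Delta(y;v_i,v_j)\\
&\approx(1-t)\,\Delta(v_j;y,v_i)=(1-t)\,s\,\Delta(v_j;v_k,v_i).
\end{align*}
Thus $|w_i(x)|\approx1-t$, and in particular $w_i$ does not change sign in $T$.
At an interior point of the side $v_jv_k$, the vectors $X_j$ and $X_k$ point in opposite directions and $w_jX_j+w_kX_k=0$.
So the three weights have the same sign, which we make positive by the choice of orientation.

Finally, $H_jX_j=X_j$ and $|H_j-\mathrm{Id}|\le C|X_j|$. Hence $|H_jX_i-X_i|\le C|\omega(X_i,X_j)|\le C\Delta_T$, and likewise with $k$ in place of $j$. Therefore
$$
dw_i(X_i)=-\frac{\omega(H_jX_i,X_k)+\omega(X_j,H_kX_i)}{\Delta_T}=w_j+w_k+O(1)=O(1).
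$$
This completes the proof.
\end{proof}

\begin{lemma}\label{lemma:chart}
Let $V\subset\Om$ be finite, and suppose that $P:=\co(V)$ has nonempty interior.
There are points $o_0,\dots,o_n\in V$ and a chart in which:
\begin{enumerate}
\item[(i)] $o_0=0$ and, for $i\ge1$, $o_i=e_i$ and $\log_0e_i=\tau_ie_i$ with $\tau_i\approx1$;
\item[(ii)] $P$ is contained in $[-C,C]^n$ and is star-shaped with respect to $0$;
\item[(iii)] the derivatives of $\gamma$ of order at most two are bounded by $C$ on $P\times P\times[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
In constant curvature, choose $o_0,\dots,o_n\in V$ spanning a simplex of largest Lebesgue measure in the projective chart.
Compose this chart with the affine map that sends these points to $0,e_1,\dots,e_n$.
By maximality, $P\subset[-1,1]^n$. The linear part of the inverse affine map has columns $o_i-o_0$, so it is bounded.
Hence $\tau$ still has bounded derivatives, and the assertions follow from \eqref{eq:projective}.

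If $n=2$, take any $o_0\in V$, and let $o_1\in V$ be farthest from $o_0$. Use normal coordinates at $o_0$ with $o_1=(L,0)$.
Let $o_2\in V$ maximize the absolute value of the second coordinate, and call this maximum $H\in(0,L]$.
Write $\gamma=(\gamma^1,\gamma^2)$.
The first axis is a geodesic, so $\gamma^2(x,y;t)=0$ when $x_2=y_2=0$.
Hence $\gamma^2$ and its derivatives in $(x_1,y_1,t)$ are $O(|x_2|+|y_2|)$.
Similarly, $\gamma^1$ and its derivatives in $t$ are $O(|x|+|y|)$.

Every point of $P$ lies on a segment from $o_0$ to a side of $P$, and the endpoints of this side are in $V$. So $|x_1|\le CL$ and $|x_2|\le CH$ on $P$.
Now pass to the coordinates $(x_1/L,x_2/H)$. The components of $\gamma$ become $\gamma^1/L$ and $\gamma^2/H$.
Each derivative in a first coordinate produces a factor $L\le C$, and each derivative in a second coordinate produces a factor $H\le L$.
Together with the bounds above, this gives (ii) and (iii).
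In these coordinates $o_1=e_1$ and $o_2=(a,\pm1)$ with $|a|\le1$.
A linear change of coordinates, bounded and with bounded inverse, then gives (i) with $\tau_i=1$.
\end{proof}

\end{document}
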